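# Continuity of the Ising phase transition on all amenable quasi-transitive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duminil-Copin and Lis mapped planar double random currents to dimers, and deduced that the spontaneous magnetization vanishes at criticality on planar biperiodic graphs. We prove that it vanishes on every amenable quasi-transitive graph that has a phase transition. This covers all periodic finite-range ferromagnets in every dimension $d\ge2$, with no assumption of planarity or reflection positivity. Together with a theorem of Hutchcroft, it settles the question for all Cayley graphs. We also extend the dimer correspondence to arbitrary sets of sources.

## 1. Introduction

Let $G=(V,E)$ be an infinite, connected, locally finite graph with couplings $J_e>0$. We call $(G,J)$ *quasi-transitive* if the group of automorphisms preserving $J$ has finitely many orbits on $V$. We call $G$ *amenable* if $\inf|\partial\Lambda|/|\Lambda|=0$ over finite sets $\Lambda\subset V$, where $\partial$ is the edge boundary.

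The Ising model on a finite set $\Lambda$, with field $b\in\mathbb R^\Lambda$, gives $\sigma\in\{\pm1\}^\Lambda$ the weight
$$\exp\Big(\beta\sum_{e\subset\Lambda}J_e\sigma_e+b\cdot\sigma\Big),\qquad\text{where }\sigma_A=\prod_{x\in A}\sigma_x .$$
Let $\langle\cdot\rangle^+_\beta$ be the infinite-volume plus state at zero field, and let $\beta_c=\inf\{\beta:\langle\sigma_x\rangle_\beta^+>0\}$. This number is positive and does not depend on $x$.

**Theorem 1.** *Let $(G,J)$ be amenable and quasi-transitive, with $\beta_c<\infty$. Then $\langle\sigma_x\rangle^+_{\beta_c}=0$ for every $x$. Equivalently, the Gibbs state at $\beta_c$ is unique.*

**Corollary 2.** *The critical spontaneous magnetization vanishes:*

1. *for every connected, periodic, finite-range ferromagnetic pair interaction on $\mathbb Z^d$, or on a slab $\mathbb Z^d\times\{1,\dots,k\}$, with $d\ge2$;*
2. *on every unimodular transitive graph with $\beta_c<\infty$, and in particular on every such Cayley graph.*

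Part 1 is a special case of Theorem 1. Part 2 combines it with [H, Theorem 1.1], which gives the same conclusion for connected, locally finite, transitive, unimodular, nonamenable graphs.

### Previous results

Apart from Hutchcroft's theorem, the main known cases were:

- the nearest-neighbour model on $\mathbb Z^d$, by Yang for $d=2$ [Y], Aizenman–Fernández for $d\ge4$ [AF], and Aizenman–Duminil-Copin–Sidoravicius for $d=3$ [ADS];
- reflection-positive interactions with a suitable infrared bound [ADS];
- sufficiently spread-out models in $d>4$, by Sakai [S];
- amenable quasi-transitive graphs of exponential growth, by Raoufi [R1];
- planar biperiodic graphs, by Duminil-Copin and Lis [DL, Theorem 1.5].

Sufficiently weak symmetric perturbations of the square-lattice model are treated in the recent preprint [O2].

Theorem 1 removes planarity and two-dimensionality from the theorem of [DL]. The case of finite-range models on $\mathbb Z^2$ answers Question 7.1 of Aizenman, Duminil-Copin, Tassion and Warzel [ADTW]. The general amenable statement was conjectured in [R2].

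The analogous problem for Bernoulli percolation was solved in 2026, following a reduction of Kozma and Nitzan [KN]; see [O1] for quasi-transitive graphs. Jiang, Lang and Sun [JLS] extended the Kozma–Nitzan inequality to random-cluster measures, but did not deduce continuity. Our proof uses none of these results.

One ingredient is a quantitative form of the theorem of Bodineau [B] and Raoufi [R2] that the free and plus states have the same energy. Write $\langle\cdot\rangle_{\beta,h}$ for the infinite-volume limit with free boundary conditions and constant field $h\ge0$.

**Theorem 3.** *Let $(G,J)$ be amenable and quasi-transitive. Uniformly for $\beta$ in compact subsets of $(0,\infty)$, $h>0$ and $e\in E$,*
$$0\le\langle\sigma_e\rangle_{\beta,h}-\langle\sigma_e\rangle_{\beta,0}\le Ch^{1/8}.$$

Section 8 is independent of the rest. It extends the dimer correspondence [DL, Theorems 1.1 and 1.7(i)], which allows either no sources or two boundary sources, to arbitrary sources.

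### Outline

Suppose that the critical magnetization is positive. By Theorem 3, at inverse temperature $\beta_c-t$ a field of size $t$ restores almost all of it.

The main step shows that if a field $h$ does this, then so does $h^{5/4}$. For this we measure the free-energy cost of imposing a pattern of signs by a weak field. After a small change of the pattern, the field can be multiplied by $16$ while the cost at most doubles (Section 5). Iterating shows that the local sign of the configuration is nearly constant on regions of volume much larger than $h^{-5/4}$. A field $h^{5/4}$ then aligns these regions (Section 6).

Hence a field $t^{17}$ suffices. Section 7 shows that this forces spontaneous magnetization below $\beta_c$, which is a contradiction.

## 2. Preliminaries

### 2.1 Standard facts

We use the following facts; see [FV, D, JS].

- **Griffiths.** For nonnegative fields, $\langle\sigma_A\rangle$ is nonnegative and increasing in the couplings, the fields and $\Lambda$. Also $\langle\sigma_A;\sigma_B\rangle\ge0$, where the semicolon denotes covariance.
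- **FKG.** Expectations of increasing functions increase with the field, whatever its sign.
- **GHS.** For a constant field $h\ge0$, $\langle\sigma_x\rangle$ is concave in $h$. Hence $\sum_y\langle\sigma_x;\sigma_y\rangle\le1/h$.
- As $h\downarrow0$, $\langle\cdot\rangle_{\beta,h}\to\langle\cdot\rangle^+_\beta$. The plus state dominates every zero-field Gibbs state, and its truncated two-point function tends to zero with the distance.

Write $m_x(\beta,h)=\langle\sigma_x\rangle_{\beta,h}$, and let $B(x,r)$ be the graph ball.

Fix a sequence of finite sets with $|\partial\Lambda|/|\Lambda|\to0$. The notation $o(|\Lambda|)$ refers to this sequence, with all other parameters fixed. For each $R$, all but $o(|\Lambda|)$ vertices $x\in\Lambda$ satisfy $B(x,R)\subset\Lambda$. For constant nonnegative field and large $R$, local expectations near these vertices are uniformly close to their infinite-volume values, by Griffiths' inequalities.

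Passing to a subsequence, each orbit of vertices or edges has a limiting density in $\Lambda$. These densities are positive, because every sufficiently large ball meets every orbit. For an invariant function $\varphi$ on $V$, let $\bar\varphi$ be its limiting average.

### 2.2 Geometry

A quasi-transitive graph is either quasi-isometric to $\mathbb Z$ or satisfies
$$|B(x,r)|\ge cr^2\qquad(x\in V,\ r\ge1).\tag{1}$$
This follows from the theorems of Gromov and Trofimov; see [TT] for a version requiring the growth hypothesis at only one scale. In the first case $\beta_c=\infty$. So (1) holds in the setting of Theorem 1.

A *labelling* of $\Lambda$ is an element $\tau\in\{\pm1\}^\Lambda$. Let $\partial\tau$ be the set of edges in $\Lambda$ whose endpoints have different labels, and let $d(\tau,\tau')$ be the Hamming distance. Put $\Pi_r(x,y)=\mathbf 1_{y\in B(x,r)}/|B(x,r)|$.

**Lemma 4.** *Assume (1). There are constants, independent of $r\ge1$, such that $\sum_x\Pi_r(x,y)\le C$ and, for every labelling $\tau$ of any $\Lambda\subseteq V$,*
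$$\sum_{x:B(x,r)\subseteq\Lambda}\ \sum_y\Pi_r(x,y)\mathbf 1_{\tau_x\ne\tau_y}\le Cr|\partial\tau|.\tag{2}$$
*Moreover $|\partial A|\ge c|A|^{1/2}$ for every finite $A\subset V$.*

*Proof.* This is the argument of Coulhon and Saloff-Coste [CS]. Let $\gamma_{xy}$ be a uniformly chosen geodesic from $x$ to $y$. The function $e\mapsto\sum_{x,y}\Pi_r(x,y)\mathbb P(e\in\gamma_{xy})$ is invariant. Along our fixed sequence, its sum over $e\subset\Lambda$ is at most $r|\Lambda|+o(|\Lambda|)$. Every orbit has positive density, so the function is at most $Cr$. This gives (2). The bound on $\sum_x\Pi_r(x,y)$ follows in the same way.

For the last claim, choose $r\le C|A|^{1/2}$ so that all balls of radius $r$ have at least $2|A|$ vertices. Apply (2) to the labelling of $V$ that is positive exactly on $A$. The left side is at least $|A|/2$. ∎

### 2.3 Pairs of fields

Fix a finite $\Lambda$ and $\beta$. Let $\Phi(b)$ be the logarithm of the partition function with field $b$. It is convex and even. Write $\langle\cdot\rangle_b$ for the expectation and $m_b(x)=\langle\sigma_x\rangle_b$. A number used as a field denotes the constant field.

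A *pair* is $(a,b)$ with $|b|\le a$ pointwise. Its *cost* is
$$Q(a,b)=\Phi(a)-\Phi(b).$$
Put $\delta_A=\langle\sigma_A\rangle_a-\langle\sigma_A\rangle_b$. Inequalities (3)–(5) below are due to Ginibre [G] and Lebowitz [L].

**Lemma 5.** *For every pair,*
$$|\langle\sigma_A\rangle_b|\le\langle\sigma_A\rangle_a,\tag{3}$$
$$|\langle\sigma_A\rangle_a\langle\sigma_B\rangle_b-\langle\sigma_A\rangle_b\langle\sigma_B\rangle_a|\le\delta_{A\triangle B},\tag{4}$$
$$|\langle\sigma_o\sigma_x\rangle_am_a(y)-\langle\sigma_o\sigma_y\rangle_am_a(x)|\le\langle\sigma_o;\sigma_x\sigma_y\rangle_a.\tag{5}$$
*The cost is nonnegative. It does not decrease when a coupling is increased or another pair is added.*

*Suppose that $B\subset\Lambda$ is connected, $x\in B$, and $m_a\ge m_0>0$ on $B$. Then for $A\subset B$,*
$$|\langle\sigma_A\rangle_b-\rho_A\langle\sigma_A\rangle_a|\le m_0^{-2|B|}\sum_{e\subset B}\delta_e,\qquad \rho_A=\begin{cases}1,&|A|\text{ even},\\ m_b(x)/m_a(x),&|A|\text{ odd}.\end{cases}\tag{6}$$

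*Proof.* Take independent $\sigma,\sigma'$ with fields $a,b$, and put $\chi=\sigma\sigma'$. Given $\chi$, the configuration $\sigma$ is an Ising model with nonnegative couplings $\beta J_e(1+\chi_e)$ and nonnegative fields $a+b\chi$. So the product of a spin monomial and a nonnegative function of $\chi$ has nonnegative mean. Applying this to
$$\sigma_A(1\pm\chi_A),\qquad \sigma_A\sigma_B(1-\chi_A\chi_B)(1\pm\chi_A),\qquad \sigma_o\sigma_x\sigma_y(1-\chi_x\chi_y)(1\pm\chi_x)$$
gives (3), (4) and (5). The claims about the cost follow from (3) by differentiation.

For $A\subset B$ put $r_A=\langle\sigma_A\rangle_b/\langle\sigma_A\rangle_a$. Griffiths' inequality gives $\langle\sigma_A\rangle_a\ge m_0^{|B|}$. Hence (4) gives $|r_A-r_{A\triangle e}|\le m_0^{-2|B|}\delta_e$ for edges $e\subset B$. Every $A\subset B$ is obtained from $\emptyset$ or $\{x\}$ by symmetric differences with distinct edges of a spanning tree of $B$. This proves (6). ∎

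A *probe* is a pair $(f,tf)$ with $f\ge0$ and $t\in\{\pm1\}$. Given another pair $(a,b)$, set
$$Y^\pm=\langle e^{\pm f\cdot\sigma}\rangle_a,\qquad Z^\pm=\langle e^{\pm tf\cdot\sigma}\rangle_b,\qquad I(f,t\mid a,b)=\log\frac{Y^+}{Y^-}-\log\frac{Z^+}{Z^-}.\tag{7}$$
Adding the probe to $(a,b)$ raises the cost by $\log(Y^+/Z^+)$. By FKG, $Y^+\ge Z^+$ and $Y^-\le Z^-$, so $I\ge0$.

The ratio $Y^+/Y^-$ is the odds that an extra spin, coupled to $\sigma$ through $f$, is positive. By Griffiths' inequality it increases with $a$, $\beta$ and $\Lambda$.

**Lemma 6.** *Suppose $(a,b)$ is the sum of a pair and finitely many probes $(f_i,t_if_i)$. Then*
$$\sum_i I(f_i,t_i\mid a-f_i,\,b-t_if_i)\le4Q(a,b).\tag{8}$$
*Also, for every pair and every $\theta\ge1$,*
$$Q(\theta a,\theta b)\le\theta^2Q(a,b).\tag{9}$$

*Proof.* For fields $g_1,\dots,g_4\ge0$, write $[\epsilon_1\epsilon_2\epsilon_3\epsilon_4]=\Phi(\sum_j\epsilon_jg_j)$. We first show
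$$\begin{aligned}&[{+}{+}{+}{+}]+[{+}{+}{-}{-}]+[{+}{-}{+}{-}]+[{+}{-}{-}{+}]\\&\qquad\le[{-}{+}{+}{+}]+[{+}{-}{+}{+}]+[{+}{+}{-}{+}]+[{+}{+}{+}{-}].\end{aligned}\tag{10}$$
We use the four-replica method of Ellis and Monroe [EM]. Take four configurations $\sigma^1,\dots,\sigma^4$ and put $\alpha^j=\sum_i\sigma^i-2\sigma^j$. The exponential of the right side of (10) is
$$\sum_{\sigma^1,\dots,\sigma^4}\exp\Big(\frac\beta4\sum_{xy\subset\Lambda}J_{xy}\sum_j\alpha_x^j\alpha_y^j+\sum_jg_j\cdot\alpha^j\Big).$$
At each site, $\alpha$ ranges over the eight vectors $\pm4\mathbf e_j$ and the eight vectors in $\{\pm2\}^4$ with an even number of minus signs. Every monomial has a nonnegative sum over this set. So the displayed expression is a power series in the fields with nonnegative coefficients. Replacing $g_4$ by $-g_4$ cannot increase it. Since $\Phi$ is even, this is (10).

Put $p_\pm=(a\pm b)/2$. For $0\le f\le p_+$, let
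$$\mathcal I(f)=I(f,+\mid a-f,b-f)=\Phi(a)-\Phi(a-2f)-\Phi(b)+\Phi(b-2f)\ge0.$$
If $f+f'\le p_+$, then (10) for the fields $(f,f',p_+-f-f',p_-)$ says that
$$\mathcal I(f)+\mathcal I(f')\le\mathcal I(f+f').$$
(This is an analogue of the monogamy inequality for minimal cuts [HHM].) Since $\mathcal I(p_+)=2Q(a,b)$, the probes with $t_i=+1$ contribute at most $2Q(a,b)$ to (8). Replacing $b$ by $-b$ gives the same bound for the others.

Letting $k\to\infty$ in $k\,\mathcal I(p_+/k)\le2Q$ gives $p_+\cdot(m_a-m_b)\le Q$. Similarly $p_-\cdot(m_a+m_b)\le Q$. Adding these gives $a\cdot m_a-b\cdot m_b\le2Q$. Applied to $(\theta a,\theta b)$, this says $\theta\,\partial_\theta Q\le2Q$, which proves (9). ∎

## 3. Proof of Theorem 3

Add two vertices $S,T$ to $\Lambda$. Join each to every vertex of $\Lambda$ by an edge of strength $h/2$, and keep the strengths $\beta J_e$ on the original edges. Call this graph $H$, and consider its zero-field Ising model. Conditioning on $\sigma_S=\sigma_T$ gives field $\pm h$ on $\Lambda$, and conditioning on $\sigma_S\ne\sigma_T$ gives field $0$. So, with $\theta=\langle\sigma_S\sigma_T\rangle_H$,
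$$\delta_e:=\langle\sigma_e\rangle_h-\langle\sigma_e\rangle_0=\frac{2\langle\sigma_e;\sigma_S\sigma_T\rangle_H}{1-\theta^2}.$$

Let $W^A$ be the usual weight on pairs of currents on $H$ with source sets $A$ and $\emptyset$. Use one normalization for all $A$, chosen so that $\mathbb P=W^\emptyset$ is a probability measure. Connections refer to the sum of the two currents. Let $\mathcal D=\{S\not\leftrightarrow T\}$. For $e=xy$, the switching lemma (see [D]) gives
$$\mathbb P(\mathcal D)=1-\theta^2,\qquad\langle\sigma_e;\sigma_S\sigma_T\rangle_H=W^{xyST}(\mathcal D).$$
Since $\theta=\tanh(Q(h,0)/2)$, we have $\mathbb P(\mathcal D)\ge e^{-Q(h,0)}\ge e^{-h|\Lambda|}$.

**Removing the sources.** Under $W^{xyST}$, on $\mathcal D$, exactly one of $x,y$ is connected to $S$. Fix the cluster $\mathcal C$ of $S$ and the currents on it. If $y,T\notin\mathcal C$, then adding the sources $y,T$ multiplies the total weight of the remaining currents by $\langle\sigma_y\sigma_T\rangle_{H\setminus\mathcal C}$. Requiring $y\leftrightarrow T$ instead multiplies it by the square of this number, by the switching lemma. So Cauchy–Schwarz gives
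$$W^{xyST}(\mathcal D,x\leftrightarrow S)^2\le W^{xS}(\mathcal D)\,W^{xS}(\mathcal D,y\leftrightarrow T).$$
Fixing the cluster of $T$ gives, in the same way,
$$W^{xS}(\mathcal D)\le\mathbb P(\mathcal D),\qquad W^{xS}(\mathcal D,y\leftrightarrow T)^2\le\mathbb P(\mathcal D)\,\mathbb P(\mathcal D,y\leftrightarrow T,x\leftrightarrow S).$$
Let $\pi_e$ be the probability under $\mathbb P(\cdot\mid\mathcal D)$ that $e$ has one endpoint in the cluster of $S$ and the other in the cluster of $T$. We have shown that
$$\delta_e\le4\pi_e^{1/4}.\tag{11}$$

**Counting pivotal edges.** We use a fluctuation bound in the style of [AKN]; Hutchcroft [H] used a related bound for currents. Under $\mathbb P$, the set of edges with positive total current has the law of $\omega\cup\xi$. Here $\omega$ is the set of edges on which at least one current is odd, and $\xi$ is an independent Bernoulli percolation. For $e\subset\Lambda$ its parameter is $p_e=\tanh^2(\beta J_e)$.

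The event $\mathcal D$ is decreasing. Conditioning on everything except $\xi_e$ gives $\mathbb E[p_e-\xi_e\mid\mathcal D]=p_e\pi_e$. Let $N\le C|\Lambda|$ be the number of edges in $\Lambda$. By Jensen's inequality and Hoeffding's lemma, for $v>0$,
$$v\sum_{e\subset\Lambda}p_e\pi_e\le\log\frac{\mathbb E\exp\big(v\sum_{e\subset\Lambda}(p_e-\xi_e)\big)}{\mathbb P(\mathcal D)}\le\frac{v^2N}8+h|\Lambda|.$$
Taking $v=\sqrt h$ gives $\sum_e\pi_e\le C\sqrt h\,|\Lambda|$. By (11) and Hölder's inequality, $\sum_e\delta_e\le Ch^{1/8}|\Lambda|$. All terms are nonnegative and every edge orbit has positive density. Passing to the limit in $\Lambda$ proves the theorem. ∎

## 4. Saturated sequences

In Sections 4–7 we assume, for a contradiction, that $m_x^*=\langle\sigma_x\rangle^+_{\beta_c}$ is positive for some $x$. By Griffiths' inequality it is then positive for all $x$. Put
$$m_0=\tfrac12\min_xm_x^*>0,\qquad\langle\cdot\rangle^+=\langle\cdot\rangle^+_{\beta_c}.$$

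A sequence $(\beta_n,h_n)\to(\beta_c,0)$ is *admissible* if $\beta_n\le\beta_c$ and $h_n>0$. It is *saturated* if, in addition, $\langle\cdot\rangle_{\beta_n,h_n}\to\langle\cdot\rangle^+$.

**Lemma 7.** *Let $(\beta_n,h_n)$ be admissible.*

1. *For every local function $\varphi$ with $\varphi(-\sigma)=\varphi(\sigma)$, we have $\langle\varphi\rangle_{\beta_n,h_n}\to\langle\varphi\rangle^+$.*
2. *If $\liminf\bar m(\beta_n,h_n)\ge\bar m^*$, the sequence is saturated.*
3. *If the sequence is saturated, $K>0$ is fixed and $2h_n\le s_n\to0$, then $(\beta_n-Ks_n,s_n)$ is saturated.*

*Proof.* (1) Let $|A|$ be even. Apply the infinite-volume limit of (6) to the pair $(h,0)$ at $\beta_c$, and let $h\downarrow0$. Theorem 3 gives $\langle\sigma_A\rangle_{\beta_c,0}=\langle\sigma_A\rangle^+$. Now
$$\langle\sigma_A\rangle_{\beta_n,0}\le\langle\sigma_A\rangle_{\beta_n,h_n}\le\langle\sigma_A\rangle_{\beta_c,h_n}.$$
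Free correlations are left-continuous in $\beta$, being suprema of continuous increasing functions. So both bounds tend to $\langle\sigma_A\rangle^+$.

(2) Every subsequential limit is an invariant Gibbs state at $\beta_c$, and so is dominated by the plus state. The hypothesis forces the two states to have the same one-site means. Hence they are equal.

(3) In finite volume, $\partial_\beta\sum_x\langle\sigma_x\rangle=\partial_h\sum_eJ_e\langle\sigma_e\rangle$. Integrate over $[\beta-Ks,\beta]\times[s/2,s]$, divide by $|\Lambda|$ and pass to the limit. Monotonicity and Theorem 3 give
$$\bar m(\beta-Ks,s)\ge\bar m(\beta,s/2)-CKs^{1/8}.$$
Now apply part 2. ∎

We next define probes that detect the local phase. For a radius $\ell$, put
$$B_x=B(x,\ell),\qquad M_x=\frac{\sum_{y\in B_x}\sigma_y}{\sum_{y\in B_x}m_y^*}.$$
These variables are bounded by $1/(2m_0)$. Under the plus state they tend to $1$ in probability as $\ell\to\infty$. So for each $L\ge2$ we can fix $\ell=\ell(L)$ such that, for all $x$,
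$$\big\langle\big||M_x|-1\big|\big\rangle^+<\frac1L,\qquad\langle e^{LM_x}\rangle^+<e^{L+1},\qquad\langle e^{LM_x}\rangle^+>e^L\langle e^{-LM_x}\rangle^+.\tag{12}$$
Define the field $f_x\ge0$ by $f_x\cdot\sigma=LM_x$.

## 5. Strengthening a field at small cost

For a labelling $\tau$ of $\Lambda$, let $Q(\beta,s,\tau)$ be the cost of the pair $(s,s\tau)$ at inverse temperature $\beta$.

Given $L$, call $x$ *$(\beta,h)$-good* if $B_x\subset\Lambda$ and the model on $\Lambda$ with parameters $(\beta,h)$ satisfies
$$\langle\sigma_y\rangle\ge m_0\quad(y\in B_x),\qquad\langle e^{LM_x}\rangle\ge e^L\langle e^{-LM_x}\rangle.\tag{13}$$
These inequalities persist when $\beta$ or any of the fields is increased.

**Proposition 8.** *There are constants $L,K$ with the following property. Let $h>0$ and $\beta_0>Kh$, and let $P$ be the set of $(\beta_0-Kh,h)$-good vertices. For every labelling $\tau_0$ there is a labelling $\tau_1$ such that*
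$$Q(\beta_0-Kh,16h,\tau_1)+\frac{m_0h}2\,d(\tau_0,\tau_1)\le2Q(\beta_0,h,\tau_0)+30h|\Lambda\setminus P|.$$

*Proof.* We choose $L$ and $K$ at the end. Throughout, $\beta\ge\beta_0-Kh$ and $s\ge h$.

**Step 1: random probes.** Fix a labelling $\tau$. Let $X$ be a Poisson multiset on $P$ with intensity $q$ at each vertex. Let $Q_X$ be the cost of the pair
$$a=s+\sum_{x\in X}f_x,\qquad b=s\tau+\sum_{x\in X}\tau_xf_x.$$
Define the smooth function
$$F(\beta,s,q,\tau)=-\log\mathbb Ee^{-Q_X},$$
and let $\widetilde{\mathbb E}$ be expectation with the law of $X$ tilted by $e^{-Q_X}$. Monotonicity of the cost and Jensen's inequality give
$$Q(\beta,s,\tau)\le\widetilde{\mathbb E}Q_X\le F.\tag{14}$$

For $x\in P$, let $Y_x^\pm,Z_x^\pm,I_x$ be the quantities (7) for one further probe $(f_x,\tau_xf_x)$. Put
$$u_x=\frac12\Big(1-\frac{\tau_xm_b(x)}{m_a(x)}\Big)\in[0,1].$$
Differentiation gives
$$\partial_\beta F=\widetilde{\mathbb E}\sum_eJ_e\delta_e,\qquad\partial_qF=\widetilde{\mathbb E}\sum_{x\in P}\Big(1-\frac{Z_x^+}{Y_x^+}\Big),\qquad\partial_sF=\widetilde{\mathbb E}\sum_{x\in\Lambda}\big(m_a(x)-\tau_xm_b(x)\big).$$
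In particular,
$$2m_0\,\widetilde{\mathbb E}\sum_{x\in P}u_x\le\partial_sF\le2\,\widetilde{\mathbb E}\sum_{x\in P}u_x+2|\Lambda\setminus P|.\tag{15}$$
The Poisson identity $\mathbb E\sum_{x\in X}\varphi(x,X-x)=q\sum_{x\in P}\mathbb E\varphi(x,X)$, together with (8) and (14), gives
$$q\,\widetilde{\mathbb E}\sum_{x\in P}\frac{Z_x^+}{Y_x^+}I_x\le4\widetilde{\mathbb E}Q_X\le4F.\tag{16}$$

**Step 2: local estimates.** Expand the exponentials in (7) into spin monomials and apply (6). This gives
$$\big|Z_x^\pm-(1-u_x)Y_x^\pm-u_xY_x^\mp\big|\le\Delta_x,\qquad\text{where }\Delta_x=C(L)\sum_{e\subset B_x}\delta_e.\tag{17}$$
There is $C_1=C_1(L)\ge1$ such that $8\,\widetilde{\mathbb E}\sum_{x\in P}\Delta_x\le C_1\partial_\beta F$.

Since $Y_x^+\ge1$, (17) gives $1-Z_x^+/Y_x^+\le u_x+\Delta_x$. Hence
$$\partial_qF\le m_0^{-1}\partial_sF+C_1\partial_\beta F.$$
So $F(\beta+C_1v,\,s+v/m_0,\,q-v,\,\tau)$ is nondecreasing in $v\in[0,q]$. Comparing the endpoints and using (9), we obtain
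$$F(\beta,s,q,\tau)\le\Big(1+\frac q{m_0s}\Big)^2Q(\beta+C_1q,s,\tau).\tag{18}$$

Next suppose that $8\Delta_x\le u_x\le3/4$. Then (17) and (13) give
$$\frac{Z_x^+}{Y_x^+}\ge1-\frac98u_x\ge\frac18,\qquad\frac{Z_x^-}{Y_x^-}\ge1-u_x+\frac78e^Lu_x\ge e^{Lu_x/2}.$$
The last inequality uses $\frac78e^L\ge e^{L/2}$ and convexity. Since $Y_x^+\ge Z_x^+$, it follows that $I_x\ge Lu_x/2$.

Let $U=\{x\in P:u_x>3/4\}$. In all cases we have
$$u_x\le\frac{16}L\,\frac{Z_x^+}{Y_x^+}I_x+\mathbf 1_{x\in U}+8\Delta_x.$$
With (15) and (16), this gives
$$\partial_sF\le\frac{128F}{Lq}+2\widetilde{\mathbb E}|U|+2C_1\partial_\beta F+2|\Lambda\setminus P|.\tag{19}$$

**Step 3: optimizing the labels.** Fix $q=\varepsilon h$ with $0<\varepsilon\le m_0$, and put $\kappa=m_0h/2$. Define
$$\Psi_0(\beta,s)=\min_\tau\big[Q(\beta,s,\tau)+\kappa d(\tau,\tau_0)\big],\qquad\Psi(\beta,s)=\min_\tau\big[F(\beta,s,q,\tau)+\kappa d(\tau,\tau_0)\big].$$
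Both functions are nonnegative, locally Lipschitz and nondecreasing in $\beta$. By (14) and (18),
$$\Psi_0(\beta,s)\le\Psi(\beta,s)\le(1+3\varepsilon/m_0)\,\Psi_0(\beta+C_1\varepsilon h,s).\tag{20}$$

Let $\tau$ attain the minimum in $\Psi(\beta,s)$, and fix $X$. Let $\tau^U$ be $\tau$ with the labels on $U$ reversed. Put $b'=b+s(\tau^U-\tau)$, leaving the probes unchanged. On $U$ we have $\tau_xm_b(x)\le-m_0/2$, so convexity of $\Phi$ gives
$$\Phi(b')\ge\Phi(b)+sm_0|U|.$$
Removing the probes from $(a,b')$ does not increase its cost. Therefore
$$Q(\beta,s,\tau^U)\le Q(a,b')\le Q_X-2\kappa|U|.$$
It follows that $\Psi_0\le Q_X+\kappa d(\tau,\tau_0)-\kappa|U|$. Averaging and using (14), we get
$$\kappa\,\widetilde{\mathbb E}|U|\le\Psi-\Psi_0.$$

Wherever $\Psi$ is differentiable, its gradient is that of $F$ at a minimizing labelling. So (19) gives, almost everywhere,
$$\partial_s\Psi\le\frac{128\Psi}{L\varepsilon h}+\frac{4(\Psi-\Psi_0)}{m_0h}+2C_1\partial_\beta\Psi+2|\Lambda\setminus P|.\tag{21}$$

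**Step 4: averaging over the temperature.** Take $K\ge2C_1$ and put $Q_0=Q(\beta_0,h,\tau_0)$. Let $\operatorname{Av}$ denote the average over $\beta\in[\beta_0-Kh,\beta_0-Kh/2]$, and let $h\le s\le16h$.

By (9), $\Psi_0\le256Q_0$ for $\beta\le\beta_0$. By (20), $\Psi\le1024Q_0$ on the averaging interval. Hence
$$\operatorname{Av}\partial_\beta\Psi\le\frac{2048Q_0}{Kh},\qquad\operatorname{Av}(\Psi-\Psi_0)\le256Q_0\Big(\frac{3\varepsilon}{m_0}+\frac{2C_1\varepsilon}K\Big).$$
For the second bound we used (20): the shift by $C_1\varepsilon h$ changes only a fraction $2C_1\varepsilon/K$ of the averaging interval. Also, (20) gives $\operatorname{Av}\Psi(\cdot,h)\le(1+3\varepsilon/m_0)Q_0$.

Average (21) and integrate over $s\in[h,16h]$. This yields
$$\Psi_0(\beta_0-Kh,16h)\le\operatorname{Av}\Psi(\cdot,16h)\le Q_0+C_0\Big(\varepsilon+\frac1{L\varepsilon}+\frac{C_1}K\Big)Q_0+30h|\Lambda\setminus P|,$$
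where $C_0\ge1/m_0$ depends only on $m_0$. Now choose, in this order,
$$\varepsilon=\frac1{3C_0},\qquad L=9C_0^2,\qquad K=3C_0C_1(L).$$
Take $\tau_1$ to be a minimizer in $\Psi_0(\beta_0-Kh,16h)$. ∎

Iterating shows that a labelling of small cost is close to one with a small boundary.

**Corollary 9.** *Let $(\beta_n,h_n)$ be saturated. There are $C,s_*>0$ such that, for all large $n$ and all $s\in[2h_n,s_*]$, every labelling $\tau$ admits a labelling $\tau'$ with*
$$d(\tau,\tau')\le\frac Cs\,Q(\beta_n,s,\tau)+o(|\Lambda|),\qquad|\partial\tau'|\le Cs^{-1/4}Q(\beta_n,s,\tau)+o(|\Lambda|).$$
*The error terms are uniform in $\tau$.*

*Proof.* Take $L,K$ from Proposition 8. There is $s_*>0$ such that, for all large $n$ and all $v\in[2h_n,s_*]$, the infinite-volume state at $(\beta_n-2Kv,v)$ satisfies (13) strictly at every vertex. Otherwise there would be a sequence of failures with $n\to\infty$ and $v\to0$, contradicting Lemma 7(3) and (12). So all but $o(|\Lambda|)$ vertices are $(\beta_n-2Kv,v)$-good. We may also assume $\beta_n-2Ks_*\ge\beta_c/2$.

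Put $s_j=16^js$, and let $k$ be the last index with $s_k\le s_*$. Put $\beta^{(0)}=\beta_n$ and $\beta^{(j+1)}=\beta^{(j)}-Ks_j$, so that $\beta^{(j+1)}\ge\beta_n-2Ks_j$. Write $Q_0=Q(\beta_n,s,\tau)$. Proposition 8 gives labellings $\tau=\tau_0,\tau_1,\dots,\tau_k$ with
$$Q(\beta^{(j)},s_j,\tau_j)\le2^jQ_0+o(|\Lambda|),\qquad d(\tau_j,\tau_{j+1})\le\frac{4Q_0}{8^jm_0s}+o(|\Lambda|).$$
Take $\tau'=\tau_k$. Summing over $j$ proves the first bound.

For the second, choose a matching inside $\partial\tau'$ of size at least $c|\partial\tau'|$. Set all other couplings to zero, which does not increase the cost. A matching edge $e$, with $w=\beta^{(k)}J_e$, then contributes
$$\log\frac{e^w\cosh(2s_k)+e^{-w}}{e^w+e^{-w}\cosh(2s_k)}.$$
This is bounded below by a positive constant, because $s_k>s_*/16$ and $\beta^{(k)}\ge\beta_c/2$. So $|\partial\tau'|\le C2^kQ_0+o(|\Lambda|)$, and $2^k\le(s_*/s)^{1/4}$. ∎

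## 6. Saturation improves itself

**Proposition 10.** *If $(\beta_n,h_n)$ is saturated, then so is $(\beta_n,h_n^{5/4})$.*

*Proof.* Fix $\eta\in(0,1/2)$. In this proof, $M_x$ and $f_x$ are defined by (12) with $L=1/\eta$. We take $n$ large in terms of $\eta$, and then $\Lambda$ large. Constants $C$ do not depend on $\eta$ or $n$; constants $C_\eta$ may depend on $\eta$. We work at inverse temperature $\beta_n$, and write $h=h_n$ and $h'=h^{5/4}$.

Let $\sigma$ be sampled on $\Lambda$ with field $h'$. Let $P=\{x:B(x,R)\subset\Lambda\}$, where $R$ is large in terms of $n$. For $x\in P$, let $\zeta_x$ be the sign of $M_x$, with $\zeta_x=1$ if $M_x=0$. For large $n$ and all $x\in P$, the following hold.

**(a)** $\mathbb E|M_x-\zeta_x|\le\eta$ and $\mathbb E[\zeta_x\sigma_x]\ge m_x^*-2\eta$.

Indeed, $|M_x-\zeta_x|=\big||M_x|-1\big|$ and $M_x\sigma_x$ are even functions, and $\langle M_x\sigma_x\rangle^+\ge m_x^*$. Apply Lemma 7(1) and (12).

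**(b)** $\langle e^{LM_x}\rangle_a\ge e^L\langle e^{-LM_x}\rangle_a$ for every field $a\ge h$.

This follows from saturation, (12) and monotonicity.

**(c)** There is $R_0=R_0(\eta)$ such that $\langle e^{LM_x}\rangle_a\le e^{L+1}$ whenever $a\ge0$ equals $h$ on $B(x,R_0)$.

To see this, choose $R_0$ so that the middle inequality of (12) holds in $B(x,R_0)$ with plus boundary conditions at $\beta_c$. Then use continuity in $h$ and Griffiths' inequalities.

We also use an elementary entropy bound. Let $\omega=\omega(\sigma)$ take at most $2^k$ values, and let $\varphi_\omega$ be functions indexed by these values. Then
$$\mathbb E\log\langle e^{\varphi_\omega}\rangle_{h'}\ge\mathbb E\varphi_{\omega}(\sigma)-k\log2,\tag{22}$$
where $\omega$ is held fixed in the inner average. To prove this, restrict the inner average to configurations with the given value of $\omega$, and apply Jensen's inequality.

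**Step 1: a sparse sample predicts the local signs.** Let $X$ be a Poisson multiset on $P$ of intensity $h$, independent of $\sigma$. Consider the random pair
$$a=h+\sum_{x\in X}f_x,\qquad b=h'+\sum_{x\in X}\zeta_xf_x.$$
Add the fields $f_x$ to $h$ one at a time. By (c), a point with no other point of $X$ within distance $R_0+\ell$ raises $\Phi$ by at most $L+1$. Every other point raises it by at most $C_\eta$, and their expected number is at most $C_\eta h^2|\Lambda|$. Hence
$$\mathbb E\Phi(a)-\Phi(h')\le h|\Lambda|+(L+1)h|P|+C_\eta h^2|\Lambda|.$$
Applying (22) given $X$, with $\omega=(\zeta_x)_{x\in X}$, and using (a), we get
$$\mathbb E\Phi(b)-\Phi(h')\ge\big(L(1-\eta)-\log2\big)h|P|\ge(L-2)h|P|.$$
Thus $\mathbb EQ(a,b)\le5h|\Lambda|$ for large $n$. By (8) and the Poisson identity,
$$\sum_{x\in P}\mathbb E\,I(f_x,\zeta_x\mid a,b)\le20|\Lambda|.$$

For $x\in P$, set $\tau_x=1$ if $\langle e^{LM_x}\rangle_b\ge\langle e^{-LM_x}\rangle_b$, and $\tau_x=-1$ otherwise. Set $\tau=1$ outside $P$. This labelling depends only on $X$ and $\omega$. If $\tau_x\ne\zeta_x$, then (b) gives $I(f_x,\zeta_x\mid a,b)\ge L$. Therefore
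$$\mathbb E\,\#\{x\in P:\tau_x\ne\zeta_x\}\le20\eta|\Lambda|.\tag{23}$$

**Step 2: the prediction has small cost.** Put $s=2h/\eta$. Since $\bar m(\beta_c,s)\to\bar m^*$,
$$\Phi(s)\le\Phi(0)+s(\bar m^*+\eta)|\Lambda|.$$
On the other hand,
$$\Phi(s\tau)\ge\Phi(s\tau+h')-h'|\Lambda|\ge\Phi(0)-h'|\Lambda|+\log\langle e^{s\tau\cdot\sigma}\rangle_{h'}.$$
By (a) and (23), $\mathbb E[\tau\cdot\sigma]\ge(\bar m^*-C\eta)|\Lambda|$. Apply (22) again; the mean entropy loss is at most $h|\Lambda|$. We obtain
$$\mathbb EQ(\beta_n,s,\tau)\le C\eta s|\Lambda|.$$
Corollary 9 and (23) now give a random labelling $\tau'$ with
$$\mathbb E\,\#\{x\in P:\tau'_x\ne\zeta_x\}\le C\eta|\Lambda|,\qquad\mathbb E|\partial\tau'|\le C_\eta h^{3/4}|\Lambda|.\tag{24}$$

**Step 3: the field $h'$ aligns the signs.** Put $r=\lceil h^{-2/3}\rceil$. Then
$$rh^{3/4}\to0,\qquad r^2h'\to\infty.$$
Let $P'=\{x:B(x,r)\subset P\}$, which contains all but $o(|\Lambda|)$ vertices of $\Lambda$. For $x\in P'$, put $N_x=\sum_y\Pi_r(x,y)M_y$. By (a), Lemma 4 and (24),
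$$\sum_{x\in P'}\mathbb E|N_x-\zeta_x|\le\eta|\Lambda|+2\sum_{x\in P'}\sum_y\Pi_r(x,y)\mathbb P(\zeta_x\ne\zeta_y)\le C\eta|\Lambda|.$$

Write $N_x=w\cdot\sigma$. Then $w\ge0$ and $\sum_zw_z\le1/(2m_0)$, and (1) gives $\max_zw_z\le C_\eta/r^2$. So $\mathbb EN_x\ge0$, and GHS gives
$$\operatorname{Var}N_x\le\frac{C_\eta}{r^2h'}\longrightarrow0.$$
If $\zeta_x=-1$, then either $N_x\le-1/2$ or $|N_x-\zeta_x|\ge1/2$. The inequalities of Chebyshev and Markov therefore give
$$\sum_{x\in P'}\mathbb P(\zeta_x=-1)\le C\eta|\Lambda|.$$

Finally, $\mathbb E\sigma_x\ge\mathbb E[\zeta_x\sigma_x]-2\mathbb P(\zeta_x=-1)$. With (a), this shows that $\bar m(\beta_n,h')\ge\bar m^*-C\eta$ for all large $n$. Since $\eta$ is arbitrary, Lemma 7(2) completes the proof. ∎

## 7. Proof of Theorem 1

Let $O$ be a set of representatives of the vertex orbits, and put
$$D(\beta,h)=\sum_{o\in O}\sum_{e\in E}\langle\sigma_o;\sigma_e\rangle_{\beta,h}.$$
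In finite volume, $\sum_eJ_e\langle\sigma_o;\sigma_e\rangle=\partial_\beta\langle\sigma_o\rangle$. So Fatou's lemma gives, uniformly in $h$,
$$\int_0^{\beta_c}D(\beta,h)\,d\beta\le C.\tag{25}$$
The next lemma bounds a spatial gradient by this temperature derivative, an idea of Lebowitz and Pfister [LP].

**Lemma 11.** *Let $\beta\in[\beta_c/2,\beta_c]$ and $0<h\le1$. If $\min_xm_x(\beta,2h)\ge m_0$, then for every $o$,*
$$m_o(\beta,2h)-m_o(\beta,h)\le C\big(1+D(\beta,h)\big)h^{1/16}.$$

*Proof.* We omit $\beta$ from the notation and work in infinite volume. By concavity, $m_x(h)\ge m_0/2$ for all $x$. Put
$$g(x)=\frac{\langle\sigma_o;\sigma_x\rangle_h}{m_x(h)}=\frac{\langle\sigma_o\sigma_x\rangle_h}{m_x(h)}-m_o(h)\ge0.$$
By (5), $\sum_{xy\in E}|g(x)-g(y)|\le CD$. By GHS, $g$ is summable, so $\{g>v\}$ is finite for every $v>0$.

Let $r=\lceil h^{-1/16}\rceil$, and let $y$ minimize $g$ on $B(o,r)$. For $0<v<g(y)$, the set $\{g>v\}$ contains this ball. By Lemma 4 and (1), its boundary has at least $cr$ edges. Integrating over $v$ gives $crg(y)\le CD$. Hence
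$$\langle\sigma_o;\sigma_y\rangle_h\le CD/r.$$

Take a geodesic $o=y_0,\dots,y_k=y$. Apply (4), for the pair $(2h,h)$, to the successive sets $\{o\}\triangle\{y_i\}$. Their correlations at field $2h$ are at least $m_0^2$. By Theorem 3, the ratio $\langle\sigma_o\sigma_{y_i}\rangle_h/\langle\sigma_o\sigma_{y_i}\rangle_{2h}$ therefore changes by at most $Ch^{1/8}$ at each step. It starts at $1$, so
$$\langle\sigma_o\sigma_y\rangle_h\ge\langle\sigma_o\sigma_y\rangle_{2h}-Crh^{1/8}\ge m_o(2h)m_y(2h)-Crh^{1/8}.$$
The left side is at most $m_o(h)m_y(2h)+CD/r$. Dividing by $m_y(2h)\ge m_0$ proves the lemma. ∎

*Proof of Theorem 1.* Take $t_n\downarrow0$. The sequence $(\beta_c,t_n/2)$ is saturated. By Lemma 7(3), so is $(\beta_c-t_n,t_n)$. Apply Proposition 10 thirteen times. Since $(5/4)^{13}>17$, we obtain a saturated sequence $(\beta_c-t_n,h_n)$ with $h_n\le t_n^{17}$. For large $n$, it follows that
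$$m_x(\beta,h_n)\ge\tfrac32m_0\qquad\text{for all }x\text{ and all }\beta\ge\beta_c-t_n.$$

By (25), there is $\beta\in(\beta_c-t_n,\beta_c)$ such that
$$\sum_{j\ge1}\big(1+D(\beta,2^{-j}h_n)\big)(2^{-j}h_n)^{1/16}\le\frac{Ch_n^{1/16}}{t_n}\le Ct_n^{1/16}.$$
Take $n$ so large that this bound, multiplied by the constant of Lemma 11, is below $m_0/2$. By induction on $j$, Lemma 11 gives $m_x(\beta,2^{-j}h_n)\ge m_0$ for all $x$ and $j$. Letting $j\to\infty$ gives $\langle\sigma_x\rangle_\beta^+\ge m_0$. This contradicts $\beta<\beta_c$. ∎

## 8. The dimer correspondence with arbitrary sources

In this section $G$ is a finite connected simple plane graph with at least one edge, and weights $x_e\in(0,1)$.

We recall the graph $G^d$ of [DL]. Each edge $e$ becomes three parallel *long* edges of weights $x_e$, $2x_e/(1-x_e^2)$ and $x_e$. The middle one is oriented opposite to the other two. Each vertex becomes a cycle of *short* edges of weight $1$. Two consecutive long edges end at adjacent vertices of this cycle if one points in and the other out. Otherwise they end at the same vertex.

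To *twist* a corner of $G$ is to exchange these two ways of attaching the long edges that bound it. Twisting twice has no effect.

Let $B$ be any even set of vertices. Choose a set of edges whose odd-degree vertices are exactly $B$. For each chosen edge, pick one side and twist the two corners at its ends on that side. Call the resulting planar graph $G_B^d$. Every face of $G$ has an even number of twisted corners, and a vertex has an odd number exactly when it lies in $B$.

As in [DL], a dimer cover defines a current $\omega$. An edge of $G$ is absent, even or odd according as the cover uses zero, two, or an odd number of its long edges.

**Theorem 12.** *For every even set $B$, this map sends the dimer measure on $G_B^d$ to the double random current measure with sources $B$.*

*Proof.* By [Li, Theorem 3.2] (see [DL, (2.2)]), the double current measure gives each $\omega$ with sources $B$ a weight proportional to
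$$2^{k(\omega)}\prod_{e\text{ odd}}\frac{2x_e}{1-x_e^2}\prod_{e\text{ even}}\frac{2x_e^2}{1-x_e^2}.\tag{26}$$
Here $k(\omega)$ counts clusters, including isolated vertices. We compute the total dimer weight above an arbitrary $\omega$.

At an isolated vertex, the short cycle has two covers if the vertex is outside $B$, and none otherwise. At any other vertex, the chosen long edges extend to a cover of the cycle exactly when consecutive ones are at odd distance along it. The extension is then unique. In particular, an even edge must use its middle long edge.

Give each side of an edge of $\omega$ the orientation of the nearest used long edge. The two sides of an odd edge point the same way, and those of an even edge point opposite ways. So each edge carries one bit. Both values of the bit have the weight shown in (26). For odd edges this follows from
$$2x_e+x_e^2\,\frac{2x_e}{1-x_e^2}=\frac{2x_e}{1-x_e^2}.$$

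Call a corner of a cluster twisted if it contains an odd number of twisted corners of $G$. The odd-distance condition says that at an untwisted corner one side points in and the other out. At a twisted corner, both point in or both point out.

For each cluster with edges, these conditions prescribe the sum modulo $2$ of two bits along each edge of its medial graph. That graph is connected and plane. So there are two solutions if the conditions are consistent around every vertex and every face of the cluster, and none otherwise.

Consistency around a vertex means that its numbers of odd edges and of twists have the same parity. So the dimer weight vanishes unless $\omega$ has sources $B$. Assume that it does.

Consistency around a face $\mathcal F$ of a cluster means that the cluster has an even number of twisted corners in $\mathcal F$. The faces of $G$ inside $\mathcal F$ contain an even number of twists in total. The twists at vertices strictly inside $\mathcal F$ are also even in number, because these vertices form whole clusters and each cluster contains an even number of sources. So the condition holds.

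Every cluster therefore contributes a factor $2$, and the total dimer weight is (26). ∎
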